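\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{example}{Example}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\UU}{\mathrm{U}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\tr}{\mathrm{tr}}
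\newcommand{\sh}{\mathrm{sh}}
\newcommand{\rank}{\mathrm{rank}}
\newcommand{\ve}{\varepsilon}
\newcommand{\lla}{\langle\!\langle}
\newcommand{\rra}{\rangle\!\rangle}

\allowdisplaybreaks[1]

\begin{document}

\title{Specht modules for the finite classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
James constructed the unipotent modules of the finite general linear groups as analogues of Specht modules. This paper gives such a construction for the finite unitary, symplectic and orthogonal groups in odd characteristic. We attach to a nilpotent element a tensor product of Weil representations, and write down in it an explicit generalized Gelfand--Graev vector that plays the role of a polytabloid. In characteristic zero the modules spanned by these polytabloids are all of the irreducible unipotent modules, including the cuspidal ones. In every nondefining characteristic their heads are all of the simple modules of the unipotent blocks.
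\end{abstract}

\section{Introduction}

Lusztig's classification \cite{Lu} describes the unipotent characters of a finite group of Lie type, but it does not provide a workable model for the modules that afford them. For $\GL_n(\FF_q)$ such a model is due to James \cite{Ja}, who built the unipotent modules over fields of characteristic prime to $q$ by imitating the Specht modules of the symmetric group. Andrews and Thiem \cite{AT} proposed Kawanaka's generalized Gelfand--Graev (GGG) representations \cite{Ka} as a route to constructions of this kind in other types. Andrews \cite{An1} carried out their program for $\GL_n(\FF_q)$ (see also \cite{An2}).

The construction for $\GL_n(\FF_q)$ uses two modules that meet in exactly one constituent: a GGG module and a permutation module on flags. The first exists in every type. The second is the obstacle, because in the other classical groups the permutation modules on flags miss every unipotent representation outside the principal series.

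We replace the flags by a \emph{tower} $t$. It consists of a nilpotent element $x$, the spaces $V/\ker x^k$ (some of them enlarged by a line), and some signs. A tower determines a module $M^t$ inside a tensor product of Weil representations, and a vector $p_t\in M^t$, which we call its polytabloid. The \emph{Specht module} $S^t$ is the span of the translates of $p_t$. No character values or cohomology enter these definitions.

\begin{theorem}\label{Main}
Let $q$ be a power of an odd prime $p$, and let $G$ be one of $\UU_n(\FF_q)$, $\Sp_{2n}(\FF_q)$, $\OO_{2n+1}(\FF_q)$, $\OO^\pm_{2n}(\FF_q)$. Let $K$ be a field of characteristic $\ell\neq p$ that contains a primitive $p$th root of unity.
\begin{enumerate}
\item[(a)] For every tower $t$, the $KG$-module $S^t$ has a unique maximal submodule, and the quotient $D^t$ is absolutely simple. If $\ell=0$, then $S^t=D^t$.
\item[(b)] If $\ell=0$, then the modules $S^t$, for $t$ a labelled tower, are the irreducible unipotent modules of $G$, each occurring once.
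\item[(c)] If $\ell>0$, then the modules $D^t$ are the simple modules of the unipotent blocks of $G$, each occurring once. Here $t$ runs over the labelled towers if $\ell$ is odd, and over the plain towers if $\ell=2$.
\end{enumerate}
\end{theorem}

The labelled and plain towers are listed in Section \ref{SectionLabels}. Three lines of earlier work are close to this theorem.
\begin{description}
\item[(Theta)] Adams--Moy \cite{AM} found the cuspidal unipotent representations among iterated theta lifts, and the theta correspondence of complex characters is now known completely \cite{AMR,MQZ,Pa}. Gurevich--Howe \cite{GH} and Kriz \cite{Kr} use it to obtain complex irreducible representations recursively. Our chains of spaces are those of Kraft--Procesi \cite{KP}, and similar chains are used for real groups in \cite{BMSZ}.
\item[(Models)] Gomez--Zhu \cite{GZ} showed that over a local field the theta correspondence transfers generalized Whittaker models by removing a column from a nilpotent orbit. Wang \cite{Wa} proved a finite field version for symplectic and orthogonal groups, with complex coefficients and $p$ large.
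\item[(Blocks)] The simple modules of the unipotent blocks have been counted \cite{Ge2,Ge3,GeH} and labelled by means of unitriangular decomposition matrices \cite{BDT,Ch,Ge1}.
\end{description}
What is new here is a closed form for a generator of each module, valid over every coefficient field at once, together with the proof that the resulting lists are complete. To our knowledge no such construction was available for these groups.

The main result of Section \ref{SectionDescent} (Theorem \ref{Descent}) is an integral form of the Gomez--Zhu theorem for every odd $p$. Its proof is short, because the Weyl symbol of a GGG idempotent turns out to be the indicator function of a disjoint union of affine spaces. The main result of Section \ref{SectionSpecht} (Theorem \ref{MultiplicityOne}) is that $p_t$ is the only GGG vector of its type in $M^t$, up to scalars. This gives an analogue of James's submodule theorem and a formula for the Gram matrix of $D^t$. Section \ref{SectionClassification} proves that the lists are complete (Theorems \ref{CharZero} and \ref{CharEll}) and deduces a column removal rule for decomposition numbers.

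We do not treat even $q$ or the exceptional groups, and we give spanning sets rather than bases.

\section{Preliminaries}

This section sets up the notation for classical groups, GGG representations and Weil representations, and states the results that we quote. Throughout, $R=\ZZ[1/p,e^{2\pi i/p}]$ and $\psi:\FF_q^+\to R^\times$ is a nontrivial character. We fix a ring homomorphism $R\to K$.

\subsection{Formed spaces and nilpotent elements}

Let $E$ be $\FF_q$ or $\FF_{q^2}$, and let $a\mapsto\bar a$ generate the Galois group of $E$ over $\FF_q$. A \emph{formed space of sign $\pm$} is a finite dimensional $E$-space $V$ with a nondegenerate sesquilinear form such that $\langle v,u\rangle=\pm\overline{\langle u,v\rangle}$. We call $V$ \emph{unitary} if $E\neq\FF_q$, and \emph{orthogonal} or \emph{symplectic} otherwise. The adjoint of a linear map $S$ between formed spaces is defined by $\langle Su,v\rangle=\langle u,S^*v\rangle$. Let $G=G(V)$ be the isometry group of $V$, and let
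$$\fg=\fg(V)=\{a\in\End_E(V)\mid a^*=-a\}.$$
We write $\Tr$ for the trace over $\FF_q$. The form $\Tr(ab)$ is nondegenerate on $\fg$.

Let $x\in\fg$ be nilpotent, with Jordan type $\sh(x)=\lambda$. By \cite[IV.2]{SS} there is an orthogonal decomposition
\begin{equation}\label{Blocks}
V=\bigoplus_{j\geq1} N_j\otimes E^j,
\end{equation}
where $x$ acts on $E^j$ as one Jordan block, and $N_j$ is a formed space whose sign is $(-1)^{j-1}$ times that of $V$. The isometry types of the $N_j$ determine the $G$-orbit of $x$, and they are arbitrary subject to the isometry type of $V$.

Give the Jordan basis of $E^j$ the degrees $j-1,j-3,\ldots,1-j$. In other words, write a basis of $V$ into the Ferrers diagram of $\lambda$ with its rows centered, as in \cite{AT}. We obtain a grading $V=\bigoplus V(i)$ in which $x$ has degree $-2$, and $V(i)\perp V(i')$ unless $i+i'=0$. A \emph{graded nilpotent} is an element $x$ together with such a grading. Spaces of linear maps inherit gradings, and we write $V(\geq i)$, $\fg(i)$, and so on.

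The quotient $V/\ker x^k$ is a formed space under $\langle u,x^kv\rangle$, of dimension
$$r_k(\lambda)=\sum_i\max(\lambda_i-k,0).$$
Dominance order is given by $\mu\preceq\lambda$ if and only if $r_k(\mu)\leq r_k(\lambda)$ for all $k$. If $V/\ker x^k$ is orthogonal, then by (\ref{Blocks})
\begin{equation}\label{Disc}
\mathrm{disc}(V/\ker x^k)=c\cdot\mathrm{disc}(N_{k+1})\,\mathrm{disc}(N_{k+3})\cdots,
\end{equation}
where $c$ depends only on $\lambda$ and $k$. Thus the isometry types of the spaces $V/\ker x^k$ determine the orbit of $x$.

\subsection{GGG representations}

Fix a graded nilpotent $x$. For $j\geq1$ let $U(j)=G\cap(1+\End(V)(\geq j))$. The Cayley transform
$$c(u)=(u-1)(u+1)^{-1}$$
is a bijection $U(j)\to\fg(\geq j)$, and $c(uu')\equiv c(u)+c(u')+[c(u),c(u')]$ modulo $\fg(\geq3)$. For $u\in U(1)$ put
$$\psi_x(u)=\psi\big(\Tr(x\,c(u))\big).$$

A map that commutes with $x$ has no component of positive degree, since it sends the top vector of a block of size $j$ into $\ker x^j\subseteq V(\leq j-1)$. Hence the alternating form $\Tr(x[a,b])$ on $\fg(1)$ is nondegenerate. Choose a Lagrangian subspace $\fl\subseteq\fg(1)$, and let $U(\frac32)$ be the group of all $u\in U(1)$ such that $c(u)\in\fl+\fg(\geq2)$. Then $\psi_x$ is a character of $U(\frac32)$, and we have idempotents
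$$e_x=\frac{1}{|U(2)|}\sum_{u\in U(2)}\psi_x(u)^{-1}u\qquad\text{and}\qquad f_x=\frac{1}{|U(\frac32)|}\sum_{u\in U(\frac32)}\psi_x(u)^{-1}u$$
in $RG$. The GGG module attached to $x$ is $KGf_x$.

By the Stone--von Neumann theorem, $U(1)$ has a unique simple module lying over $\psi_x|_{U(2)}$. It is absolutely simple, and $f_x$ has rank one on it. For any $KG$-module $N$, the space $e_xN$ is a direct sum of $\dim f_xN$ copies of this module.

\subsection{Weil representations}

Let $(W,\lla\,,\rra)$ be a symplectic space over $\FF_q$. The Weil representation \cite{Ger} is a free $R$-module $\omega_W$ of rank $|W|^{1/2}$, with an action of $\Sp(W)$ and operators $\tau(w)$, $w\in W$, such that
$$\tau(w)\tau(w')=\psi(\tfrac12\lla w,w'\rra)\,\tau(w+w')\qquad\text{and}\qquad g\,\tau(w)\,g^{-1}=\tau(gw).$$
(The formulas of the Schr\"odinger model involve only values of $\psi$, signs, and inverses of quadratic Gauss sums, so they are defined over $R$.) We use the same symbol after extending scalars to $K$ or $\CC$. Let $\chi$ be the quadratic character of $\FF_q^\times$. We need the following standard facts.
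\begin{enumerate}
\item[(W1)] There is an invariant hermitian form $(\,,)$ on $\omega_W$ with values in $R$. The $\tau(w)$ form a basis of $\End_\CC(\omega_W)$. Also $\omega_{W\perp W'}=\omega_W\otimes\omega_{W'}$.
\item[(W2)] If $\Lambda$ is Lagrangian, then the vectors fixed by $\tau(\Lambda)$ are the multiples of a vector $\phi_\Lambda$ of norm one, and the $\tau(w)\phi_\Lambda$, for $w\in W/\Lambda$, form a basis. If $g\Lambda=\Lambda$, then $g\phi_\Lambda=\chi(\det g|_\Lambda)\phi_\Lambda$.
\item[(W3)] If $I$ is isotropic, and $g$ is unipotent, stabilizes $I$ and acts trivially on $I^\perp/I$, then $g$ fixes every vector in the space $\omega_W^I$ of $\tau(I)$-invariants.
\end{enumerate}
The \emph{parity operator} $\Pi$ is $\chi(-1)^{\dim W/2}$ times the action of $-1$. It commutes with $\Sp(W)$, fixes every $\phi_\Lambda$, and satisfies $\Pi\tau(w)=\tau(-w)\Pi$.

If $V$ and $V'$ are formed spaces of opposite signs, then $W=\Hom_E(V,V')$ is symplectic under $\lla S,S'\rra=\Tr(S^*S')$, and $G(V)\times G(V')$ acts on it by $S\mapsto g'Sg^{-1}$. We let $\omega_{V,V'}$ be the restriction of $\omega_W$ to this group, with the usual twist:
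\begin{itemize}
\item if $V$ is orthogonal, the action of $g\in G(V)$ is multiplied by $\chi(\det g)^{\dim V'/2}$;
\item if $V$ is unitary, it is multiplied by $\nu(\det g)^{\dim V'}$, where $\nu$ is the quadratic character of the group of elements of norm one in $E$;
\end{itemize}
and symmetrically for $G(V')$. The twist is trivial on unipotent elements.

\subsection{Unipotent characters and blocks}

An irreducible character of $\OO(V)$ is said to be unipotent, or to have semisimple label $s$, if a constituent of its restriction to $\SO(V)$ has this property. The characters whose label is an $\ell$-element form a union of $\ell$-blocks \cite{BM}, and these are the \emph{unipotent blocks}.

The next theorem is the compatibility of the theta correspondence with Lusztig series. The first proofs \cite{AM,AMR} assumed that $q$ is large; for arbitrary odd $q$ see \cite{MQZ,Pa}.

\begin{theorem}\label{Series}
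Let $\rho\otimes\rho'$ be an irreducible constituent of $\omega_{V,V'}$ over $\CC$.
\begin{enumerate}
\item[(a)] If neither space is orthogonal of odd dimension, then $\rho$ is unipotent if and only if $\rho'$ is unipotent.
\item[(b)] If $V$ is orthogonal of odd dimension, then $\rho$ is unipotent if and only if $\rho'$ has label $\mathrm{diag}(1,-1,\ldots,-1)\in\SO_{\dim V'+1}$.
\item[(c)] If $E=\FF_q$, then the label of $\rho$ has square $1$ if and only if the label of $\rho'$ does.
\end{enumerate}
\end{theorem}

\begin{theorem}[\cite{GeH,Ge2,Ge3,Ch}]\label{Count}
Let $G_0$ be $\UU(V)$, $\Sp(V)$ or $\SO(V)$, and let $\ell\neq p$ be a prime.
\begin{enumerate}
\item[(a)] If $G_0$ is unitary or $\ell$ is odd, then the restrictions of the unipotent characters to the $\ell$-regular elements form a basis for the span of the Brauer characters of the unipotent blocks.
\item[(b)] If $\ell=2$, then the number of irreducible Brauer characters in the unipotent blocks is the number of unipotent classes of $G_0$.
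\end{enumerate}
\end{theorem}

\section{GGG vectors in the Weil representation}\label{SectionDescent}

This section determines the image of $e_x$ on $\omega_{V,V'}$. We first exhibit a subspace of the image, and then show that the image is the direct sum of its translates.

\subsection{Removing a column}

Fix a graded nilpotent $x\in\fg(V)$. Let $V^\flat=V/\ker x$, graded so that the projection $V\to V^\flat$ has degree $-1$. The map $x^\flat$ induced by $x$ is a graded nilpotent on $V^\flat$. Its diagram is obtained by removing one box from each row and centering again.

Let $Y$ be any formed space with the same sign as $V^\flat$, placed in degree zero, and put
$$V'=V^\flat\perp Y,\qquad x'=x^\flat\oplus0,\qquad W=\Hom_E(V,V'),\qquad\omega=\omega_{V,V'}.$$
Objects attached to $(V',x')$ carry a prime. The projection $T:V\to V'$ lies in $W(-1)$, and since $T^*Tv=xv$ and $T^*Y=0$, it satisfies
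$$T^*T=x\qquad\text{and}\qquad TT^*=x'.$$
The subspace $W(\geq1)$ is isotropic, with orthogonal complement $W(\geq0)$. Define
$$\Omega=\tau(T)\,\omega^{W(\geq1)}\qquad\text{and}\qquad
\begin{array}[t]{r@{\ }c@{\ }c@{\ }c}\delta:&\fg(1)\oplus\fg'(1)&\longrightarrow&W(0)\\&(a,a')&\mapsto&a'T-Ta.\end{array}$$

\begin{lemma}\label{Action}
\begin{enumerate}
\item[(a)] Let $(u,u')\in U(1)\times U'(1)$, and let $(a,a')$ be the degree one part of $(u-1,u'-1)$. For $\phi\in\omega^{W(\geq1)}$,
$$(u,u')\,\tau(T)\phi=\psi_x(u)\,\psi_{x'}(u')^{-1}\,\tau(T)\,\tau(\delta(a,a'))\,\phi.$$
\item[(b)] We have $2\lla\delta(a,a'),\delta(b,b')\rra=\Tr(x[a,b])-\Tr(x'[a',b'])$. In particular, $\delta$ is injective.
\item[(c)] If $Y=0$, or if $x$ has no block of size one, then $\delta$ is bijective.
\end{enumerate}
\end{lemma}

\begin{proof}
An element $(b,b')\in\fg\oplus\fg'$ acts on $W$ by $BS=b'S-Sb$. The operator $B$ is skew for $\lla\,,\rra$, and
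\begin{equation}\label{Moment}
\lla BT,T\rra=\Tr(xb)-\Tr(x'b').
\end{equation}

(a) Since $u=1+2c(u)+2c(u)^2+\cdots$, the pair $(u,u')$ acts on $W$ as
$$1+A+(\tfrac12A^2+B)+(\text{terms of degree at least }3),$$
where $A$ and $B$ come from the parts of $(2c(u),2c(u'))$ of degrees one and two. It therefore sends $T$ to $T+n$ with $n\in\delta(a,a')+W(\geq1)$. By (W3) it fixes $\phi$, so
$$(u,u')\,\tau(T)\phi=\tau(T+n)\phi=\psi(\tfrac12\lla n,T\rra)\,\tau(T)\,\tau(\delta(a,a'))\,\phi.$$
Only the degree one part of $n$ pairs with $T$, and $\lla A^2T,T\rra=-\lla AT,AT\rra=0$. Thus $\lla n,T\rra=\lla BT,T\rra$, and (\ref{Moment}) gives the result.

(b) For skew operators $A$ and $B$ we have $2\lla AT,BT\rra=\lla[A,B]T,T\rra$. Now apply (\ref{Moment}). The form on the right of (b) is nondegenerate, so $\delta$ is injective.

(c) Let $n_i=\dim V(i)$ and $y=\dim Y$, so that $\dim V^\flat(\pm i)=n_{i+1}$ for $i\geq0$. Put $s=\sum_{i\geq1}n_in_{i+1}$. The dimensions of $\fg(1)$, $\fg'(1)$ and $W(0)$ over $\FF_q$ are $[E:\FF_q]$ times
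$$n_0n_1+s,\qquad s+yn_2\qquad\text{and}\qquad n_0(n_1+y)+2s.$$
The third number exceeds the sum of the first two by $y(n_0-n_2)$, and $n_0-n_2$ is the number of blocks of size one.
\end{proof}

\subsection{Weyl symbols}

In this subsection $W$ is any symplectic space, and we work over $\CC$. The \emph{Weyl symbol} of $A\in\End(\omega_W)$ is the function on $W$ given by
$$\sigma_A(w)=\tr\big(A\,\tau(w)\,\Pi\,\tau(-w)\big)=\tr\big(A\,\Pi\,\tau(-2w)\big).$$
By (W1), $A$ is determined by $\sigma_A$. Conjugating $A$ by $g\in\Sp(W)$ or by $\tau(w_0)$ moves its symbol by $g$ or by $w_0$, respectively. The formula in (a) below is well known (compare \cite{Th}); we include its proof.

\begin{lemma}\label{Symbols}
\begin{enumerate}
\item[(a)] If $g\in\Sp(W)$ is unipotent, then $\sigma_g(w)=\psi(\lla c(g)w,w\rra)$.
\item[(b)] Let $I$ be isotropic and $w_0\in W$. The symbol of the orthogonal projection onto $\tau(w_0)\omega_W^I$ is the indicator function of $w_0+I^\perp$.
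\end{enumerate}
\end{lemma}

\begin{proof}
(a) Choose a $g$-stable Lagrangian $\Lambda$. The operator $g\Pi$ permutes the lines spanned by the vectors $\tau(w)\phi_\Lambda$ according to $w\mapsto-gw$. It fixes $\phi_\Lambda$ and, as $1+g$ is invertible, it stabilizes no other such line. Hence $\tr(g\Pi)=1$. Now put $a=w+c(g)w$, so that $g^{-1}a=w-c(g)w$. Then
$$\tau(a)\,g\Pi\,\tau(-a)=g\Pi\,\tau(-g^{-1}a)\tau(-a)=\psi(\lla w,c(g)w\rra)\;g\Pi\,\tau(-2w),$$
and we take traces.

(b) By (a) with $g=1$, we have $\tr(\tau(a)\Pi)=1$ for all $a$. Since $\tau(-w)\tau(a)\tau(w)=\psi(\lla a,w\rra)\tau(a)$, the symbol of $\tau(a)$ is $\psi(\lla a,w\rra)$. Average over $a\in I$ and conjugate by $\tau(w_0)$.
\end{proof}

\subsection{The image of $e_x$}

Let $V'$ be any formed space whose sign is opposite to that of $V$, and let
$$Z_x=\{S\in\Hom_E(V,V')\mid S^*S\in x+\fg(\geq-1)\}.$$

\begin{lemma}\label{AffinePieces}
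If $V^\flat$ does not embed isometrically in $V'$, then $Z_x$ is empty. If $V'=V^\flat\perp Y$, then, with $J'=G(Y)\ltimes U'(1)$,
$$Z_x=\bigsqcup_{g'\in G'/J'}g'\big(T+W(\geq0)\big).$$
\end{lemma}

\begin{proof}
Let $S\in Z_x$. Choose a graded complement $C$ to $\ker x$ in $V$, let $\pi:C\to V^\flat$ be the projection, and put $\theta=S\pi^{-1}:V^\flat\to V'$. For $u\in V(i)$ and $v\in V(j)$ with $i+j\geq2$,
\begin{equation}\label{Leading}
\langle Su,Sv\rangle=\langle u,xv\rangle.
\end{equation}
It follows that $\langle\theta y,\theta z\rangle=\langle y,(1+n)z\rangle$ for a self-adjoint $n\in\End(V^\flat)(\geq1)$. As $p$ is odd, the binomial series gives a self-adjoint square root $s\in1+\End(V^\flat)(\geq1)$ of $1+n$. Then $\theta s^{-1}$ is an isometric embedding of $V^\flat$ in $V'$. This proves the first statement.

Now let $V'=V^\flat\perp Y$. By Witt's theorem, after replacing $S$ by some $g'S$ we may assume that $\theta s^{-1}$ is the inclusion. Then $S|_C=sT|_C$. Thus $S-T$ maps $C(i)$ into $V'(\geq i)$, and $S$ maps $C(\geq i+1)$ onto $V'(\geq i)$ for $i\geq1$. Let $v\in\ker x\cap V(i)$ be nonzero, so that $i\leq0$. By (\ref{Leading}), $Sv$ is orthogonal to $S(C(\geq2-i))=V'(\geq1-i)$, which means that $Sv\in V'(\geq i)$. Therefore $S\in T+W(\geq0)$. Conversely, $T+W(\geq0)$ is contained in $Z_x$, and $Z_x$ is $G'$-stable.

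The group $J'$ stabilizes $T+W(\geq0)$, so it remains to prove disjointness. Suppose that $S$ and $g'S$ both lie in $T+W(\geq0)$. Both send $V(\geq i+1)$ onto $V'(\geq i)$ for $i\geq1$. Hence $g'$ preserves these subspaces and, by orthogonality, it preserves $V'(\geq i)$ for all $i$. Write $g'=g_0u'$ with $g_0\in G'$ of degree zero and $u'\in U'(1)$. Comparing parts of degree $-1$ gives $g_0T=T$. So $g_0$ is the identity on $V^\flat$, and $g'\in J'$.
\end{proof}

\begin{theorem}\label{Descent}
Over $R$, and over $K$, the following hold. If $V^\flat$ does not embed isometrically in $V'$, then $e_x\omega_{V,V'}=0$. If $V'=V^\flat\perp Y$, then
$$e_x\omega_{V,V'}=\bigoplus_{g'\in G'/J'}g'\Omega\;\cong\;\Ind_{J'}^{G'}\Omega.$$
Over $R$ the summands are mutually orthogonal.
\end{theorem}

\begin{proof}
An element $u\in U(2)$ acts on $W$ by $S\mapsto Su^{-1}$, and the Cayley transform of this map is $S\mapsto-Sc(u)$. By Lemma \ref{Symbols} (a), the symbol of $u$ is $\psi(\Tr(c(u)S^*S))$. Therefore
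$$\sigma_{e_x}(S)=\frac{1}{|\fg(\geq2)|}\sum_{b\in\fg(\geq2)}\psi\big(\Tr(b(S^*S-x))\big),$$
which is the indicator function of $Z_x$. If $Z_x$ is empty, then $e_x$ acts as zero. Otherwise let $P$ be the orthogonal projection onto $\Omega$. Lemmas \ref{Symbols} (b) and \ref{AffinePieces} show that $J'$ commutes with $P$ and that
$$e_x=\sum_{g'\in G'/J'}g'Pg'^{-1}.$$
If a sum of orthogonal projections of a complex inner product space is a projection, then the summands annihilate one another. All of these operators are defined over $R$, so the same identities hold over $R$ and over $K$.
\end{proof}

For a $KG'$-module $N$, define the $KG$-module
$$\Theta(N)=(\omega_{V,V'}\otimes N)^{G'}.$$
By Lemma \ref{Action} (a), $U'(2)$ acts on $\Omega$ by $\psi_{x'}^{-1}$. Frobenius reciprocity now gives the following.

\begin{corollary}\label{Transfer}
If $V^\flat$ does not embed isometrically in $V'$, then $e_x\Theta(N)=0$. If $V'=V^\flat\perp Y$, then $w\mapsto\sum_{g'\in G'/J'}g'w$ is an isomorphism
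$$(\Omega\otimes e_{x'}N)^{J'}\longrightarrow e_x\Theta(N).$$
\end{corollary}

\section{Specht modules}\label{SectionSpecht}

This section defines the modules $M^t$, $S^t$ and $D^t$, and proves Theorem \ref{Main} (a). It then extracts the invariants that we will use to tell the modules apart.

\subsection{Towers and polytabloids}

A \emph{tower} $t$ on $V$ consists of the following data.
\begin{enumerate}
\item[(T1)] A graded nilpotent $x\in\fg(V)$, with a Lagrangian $\fl\subseteq\fg(1)$. We call $\lambda=\sh(x)$ the \emph{shape} of $t$, and put $d=\lambda_1$.
\item[(T2)] Formed spaces $V_k=(V/\ker x^k)\perp Y_k$ for $0\leq k\leq d$. If $V_k$ is orthogonal, $0<k<d$, and $k$ is not a part of $\lambda$, then $Y_k$ is zero or a line. In all other cases $Y_k=0$.
\item[(T3)] Characters $\ve_k$ of $G_k=G(V_k)$. If $V_k$ is orthogonal and $Y_k=0$, then $\ve_k\in\{1,\det\}$. In all other cases $\ve_k=1$.
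\end{enumerate}
Thus $V_0=V$ and $V_d=0$. Let $x_k$ be the graded nilpotent on $V_k$ that is induced by $x$ and is zero on $Y_k$. Then $V_k=V_{k-1}^\flat\perp Y_k$, so each step of the tower is in the setting of Section \ref{SectionDescent}. For the step from $V_{k-1}$ to $V_k$ we write $W_k$, $T_k$, $\omega_k$, $\Omega_k$ and $J_k=G(Y_k)\ltimes U_k(1)$. If $Y_k\neq0$, then $Y_{k-1}=0$ and $x_{k-1}$ has no block of size one. Hence Lemma \ref{Action} (c) applies at every step.

Put
$$H=G_1\times\cdots\times G_d,\qquad J=J_1\times\cdots\times J_d,\qquad\ve=\ve_1\cdots\ve_d,$$
and note that $\ve$ is trivial on $J$. The group $G\times H$ acts on $\bW=W_1\perp\cdots\perp W_d$ and on $\omega_1\otimes\cdots\otimes\omega_d$. Our replacement for the permutation module on flags is
$$M^t=\{m\in\omega_1\otimes\cdots\otimes\omega_d\mid hm=\ve(h)m\text{ for all }h\in H\},$$
where the action of $G$ is twisted by $\ve_0$. Equivalently, $M^t=M_0$, where
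\begin{equation}\label{Recursion}
M_d=K\qquad\text{and}\qquad M_{k-1}=\ve_{k-1}\otimes\Theta(M_k).
\end{equation}

Let $\bT=(T_1,\ldots,T_d)\in\bW(-1)$. For $a=(a_0,\ldots,a_d)$ in $\fa=\fl\oplus\fg_1(1)\oplus\cdots\oplus\fg_d(1)$, put
$$\delta(a)=(a_kT_k-T_ka_{k-1})_{1\leq k\leq d}\in\bW(0),\qquad\text{and let}\qquad\Lambda=\delta(\fa)+\bW(\geq1).$$
If we sum Lemma \ref{Action} (b) over all steps, the terms telescope to $\Tr(x[a_0,b_0])=0$, so $\Lambda$ is isotropic. By Lemma \ref{Action} (b) and (c), $\delta$ is injective and $\dim\bW(0)=2\dim\fa$. Thus $\Lambda$ is Lagrangian. Define
$$v_t=\tau(\bT)\,\phi_\Lambda\qquad\text{and}\qquad p_t=\sum_{h\in H/J}\ve(h)\,h\,v_t.$$
The proof of the next theorem shows that $J$ fixes $v_t$, so the \emph{polytabloid} $p_t$ is well defined. The \emph{Specht module} of $t$ is
$$S^t=K\text{-span}\{gp_t\mid g\in G\}\subseteq M^t.$$

\subsection{The submodule theorem}

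\begin{theorem}\label{MultiplicityOne}
For every tower $t$ and every $K$, the vector $p_t$ is nonzero and $f_xM^t=Kp_t$.
\end{theorem}

\begin{proof}
Let $\boldsymbol\Omega=\Omega_1\otimes\cdots\otimes\Omega_d=\tau(\bT)\,\omega_\bW^{\bW(\geq1)}$. The space $\Omega_k$ is stable under $J_{k-1}$ and under $J_k$. Applying Corollary \ref{Transfer} to each step of (\ref{Recursion}), we obtain a $U(1)$-equivariant isomorphism
\begin{equation}\label{Summation}
\begin{array}{c@{\ }c@{\ }c}\boldsymbol\Omega^J&\longrightarrow&e_xM^t\\ w&\mapsto&\displaystyle\sum_{h\in H/J}\ve(h)\,hw.\end{array}
\end{equation}
It therefore suffices to show that $f_x\boldsymbol\Omega^J=Kv_t$.

Let $u=(u_0,\ldots,u_d)\in U(\frac32)\times U_1(1)\times\cdots\times U_d(1)$. Its degree one part $a$ lies in $\fa$, and every element of $\fa$ occurs in this way. When we apply Lemma \ref{Action} (a) to every step, the factors $\psi_{x_k}(u_k)$ with $k\geq1$ cancel. Hence
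$$u\,\tau(\bT)\phi=\psi_x(u_0)\,\tau(\bT)\,\tau(\delta(a))\,\phi\qquad\text{for }\phi\in\omega_\bW^{\bW(\geq1)}.$$
So every such $u$ multiplies $\tau(\bT)\phi$ by $\psi_x(u_0)$ if and only if $\phi$ is fixed by $\tau(\Lambda)$. By (W2), this happens exactly when $\tau(\bT)\phi\in Kv_t$.

It remains to see that $v_t$ is fixed by $G(Y_k)$ when $Y_k$ is a line. This group is generated by the reflection $r$ in $Y_k$, which fixes $\bT$ and stabilizes $\Lambda$. Write $\bW=\bW^+\perp\bW^-$ and $\Lambda=\Lambda^+\oplus\Lambda^-$ for the eigenspaces of $r$. We have $\dim\bW^-=\dim V_{k-1}+\dim V_{k+1}$, so by our choice of twist $r$ acts on $\omega_{\bW^+}\otimes\omega_{\bW^-}$ as $1\otimes\Pi$. Thus $r$ fixes $\phi_{\Lambda^+}\otimes\phi_{\Lambda^-}$, and hence it fixes $v_t$.
\end{proof}

Let $N^t$ be the largest submodule of $M^t$ that is killed by $f_x$, and define
$$D^t=S^t/(S^t\cap N^t).$$

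\begin{corollary}\label{Submodule}
Every submodule of $M^t$ either contains $S^t$ or is contained in $N^t$. The module $S^t\cap N^t$ is the unique maximal submodule of $S^t$, and $D^t$ is absolutely simple. If $\ell=0$, then $S^t=D^t$.
\end{corollary}

\begin{proof}
A submodule that is not killed by $f_x$ contains $p_t$. This gives the first two statements, apart from absolute simplicity. An endomorphism of $D^t$ acts by a scalar on the generating line $f_xD^t$, so it is a scalar. If $\ell=0$, then $S^t$ is semisimple.
\end{proof}

The vector $p_t$ is defined over $R$, and $K\otimes_RRGp_t$ maps onto $S^t$. Hence, if $\ell>0$,
\begin{equation}\label{Reduction}
\text{$D^t$ is a composition factor of a reduction modulo $\ell$ of the complex module $S^t_\CC$.}
\end{equation}
The simple module can be read off from one explicit function. For $g\in G$ let
$$\beta_t(g)=\ve_0(g)\sum_{h\in H/J}\ve(h)\,\big((g,h)v_t,\,v_t\big)\in R.$$

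\begin{corollary}
We have $f_x\,g\,p_t=\beta_t(g)\,p_t$. The module $D^t$ is isomorphic to the $K$-span of the right translates of $\beta_t$, and its dimension is the rank over $K$ of the matrix $(\beta_t(gg'))_{g,g'\in G}$.
\end{corollary}

\begin{proof}
Work first over $\CC$. If $h\notin J$, then Theorem \ref{Descent}, applied at the least $k$ with $h_k\notin J_k$, shows that $(hv_t,v_t)=0$. So $(p_t,v_t)=1$. Since $f_x$ is self-adjoint and fixes $v_t$, we get $(f_xgp_t,v_t)=\beta_t(g)$. This proves the first statement over $R$, and hence over $K$. Now send $m\in S^t$ to the function $\gamma$ defined by $f_xgm=\gamma(g)p_t$. This map is $G$-equivariant for right translation, has kernel $S^t\cap N^t$, and sends $p_t$ to $\beta_t$.
\end{proof}

\subsection{Dominance and signs}

\begin{proposition}\label{Dominance}
Let $t$ be a tower of shape $\lambda$, and let $y\in\fg(V)$ be a graded nilpotent with $e_yM^t\neq0$. Then $\sh(y)\preceq\lambda$. If $\sh(y)=\lambda$, then $V/\ker y^k$ is isometric to $V/\ker x^k$ for every $k$ with $Y_k=0$.
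\end{proposition}

\begin{proof}
By Corollary \ref{Transfer}, $V/\ker y$ embeds in $V_1$, and $e_{y_1}M_1\neq0$ for $y_1=y^\flat\oplus0$. Repeating the argument shows that $V/\ker y^k$ embeds isometrically in $V_k$ for all $k\leq d$. This gives the second statement, as well as the inequality $\rank\,y^k\leq r_k(\lambda)$ whenever $Y_k=0$.

If $Y_k\neq0$, then $Y_{k-1}=Y_{k+1}=0$ and $k$ is not a part of $\lambda$. Since $\rank\,y^k$ is a convex function of $k$,
$$\rank\,y^k\leq\tfrac12\big(\rank\,y^{k-1}+\rank\,y^{k+1}\big)\leq\tfrac12\big(r_{k-1}(\lambda)+r_{k+1}(\lambda)\big)=r_k(\lambda).\qedhere$$
\end{proof}

In particular, the orbit of $x$ is the wave front set of $S^t_\CC$ in the sense of Kawanaka.

\begin{proposition}\label{Signs}
Let $\ell\neq2$, and let $t$ and $t'$ be towers that differ only in their characters $\ve_k$ and $\ve'_k$. Suppose that $k+1$ is a part of $\lambda$, where $k$ is the least index with $\ve_k\neq\ve'_k$. Then $D^t\not\cong D^{t'}$.
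\end{proposition}

\begin{proof}
The space $N_{k+1}$ in (\ref{Blocks}) is orthogonal and nonzero, so it contains a nondegenerate line. This line gives a nondegenerate graded Jordan block of size $k+1$. Let $z\in G$ be $-1$ on this block and $1$ on its orthogonal complement. Let $z_i\in G_i$ be the map that is induced by $z$ and is the identity on $Y_i$. Then $\det z_k=-1$, and $z_i=1$ for $i>k$.

The element $(z_0,\ldots,z_d)$ fixes $\bT$, preserves the gradings and normalizes $J$. So it acts on $\boldsymbol\Omega^J$ by an invertible operator $\zeta$, which is the same for $t$ and $t'$. By Theorem \ref{MultiplicityOne}, $\boldsymbol\Omega^J$ is an absolutely simple $U(1)$-module, and (\ref{Summation}) identifies it with $e_xD^t$. Under this identification $z$ acts as $\prod_{i\geq0}\ve_i(z_i)\cdot\zeta$, and likewise for $t'$.

An isomorphism $D^t\to D^{t'}$ would induce a nonzero scalar on $\boldsymbol\Omega^J$. It would therefore force $\prod_i\ve_i(z_i)=\prod_i\ve_i'(z_i)$. But these two products differ by $\det z_k=-1$.
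\end{proof}

\section{The unipotent modules}\label{SectionClassification}

In this section we select the towers that appear in Theorem \ref{Main} and prove parts (b) and (c). In each case we show that the modules are pairwise nonisomorphic and lie in the right series, and then we count them.

\subsection{Plain and labelled towers}\label{SectionLabels}

For each nilpotent $G$-orbit fix one graded nilpotent $x$ and one $\fl$, and take all $Y_k=0$ and all $\ve_k=1$. These are the \emph{plain towers}. If $V$ is unitary, then the nilpotent orbits are indexed by the partitions of $\dim V$, and the \emph{labelled towers} are by definition the plain ones.

Suppose that $V$ is symplectic or orthogonal, and let $\lambda$ be a Jordan type that occurs in $\fg(V)$. Call $k\geq0$ an \emph{orthogonal index} if $V/\ker x^k$ is orthogonal. This means that $k$ is odd if $V$ is symplectic, and even if $V$ is orthogonal. For such $k$, the number $r_k(\lambda)$ has the same parity as the number of parts of $\lambda$ that exceed $k$. We say that
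\begin{itemize}
\item $\lambda$ is \emph{special} if $r_k(\lambda)\equiv\dim V\pmod2$ for every orthogonal index $k$ that is a part of $\lambda$;
\item an orthogonal index $k$ is \emph{marked} if $r_k(\lambda)\equiv\dim V\pmod2$ and $k+1$ is a part of $\lambda$.
\end{itemize}
The first condition is the usual one for a special partition. Let $b(\lambda)$ be the number of marked indices.

A \emph{label} consists of a special $\lambda$ and, for each marked index $k$,
\begin{enumerate}
\item[(L1)] one of the two isometry types $\eta_k$ of orthogonal spaces of dimension $r_k(\lambda)$;
\item[(L2)] a character $\ve_k\in\{1,\det\}$.
\end{enumerate}
We require that there is an $x\in\fg(V)$ of shape $\lambda$ such that each $V/\ker x^k$, for $k$ marked, has type $\eta_k$.

For each such pair $(\lambda,\eta)$ fix one graded nilpotent $x$ of this kind, and one $\fl$. Fix also a line $Y_k$ for each orthogonal index $0<k<d$ with $r_k(\lambda)\not\equiv\dim V$. This is allowed by (T2), because $\lambda$ is special. Let all other $Y_k$ be zero, and let $\ve_k=1$ if $k$ is not marked. In this way each label gives a tower, and these are the \emph{labelled towers}.

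In a labelled tower, every orthogonal $V_k$ has dimension congruent to $\dim V$ modulo $2$. This includes $V_d=0$, again because $\lambda$ is special.

\begin{example}
For $\Sp_6(\FF_q)$ there are twelve labelled towers:
$$\begin{array}{c|c|c|c}
\lambda&(\dim V_1,\ldots,\dim V_d)&\text{marked indices}&\text{labels}\\ \hline
(6)&(6,4,4,2,2,0)&\text{none}&1\\
(4,2)&(4,2,2,0)&1&4\\
(3,3)&(4,2,0)&\text{none}&1\\
(2,2,2)&(4,0)&\text{none}&1\\
(2,2,1,1)&(2,0)&1&4\\
(1^6)&(0)&\text{none}&1
\end{array}$$
For $\Sp_4(\FF_q)$ and $\lambda=(2,2)$, the tower with $V_1$ anisotropic and $\ve_1=\det$ gives the classical model of the cuspidal representation $\theta_{10}$.
\end{example}

\begin{lemma}\label{NumberOfLabels}
The number of labelled towers is the number of unipotent characters of $G$.
\end{lemma}

\begin{proof}
For unitary groups both numbers count partitions. In the other cases write $b=b(\lambda)$. By (\ref{Disc}), we can prescribe the types $\eta_k$ one at a time, starting from the largest marked index, by choosing $N_{k+1}$.

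If $V$ is symplectic, there is no constraint, and there are $4^b$ labels of shape $\lambda$. Let $V$ be orthogonal. If $\lambda$ has an odd part, and $k+1$ is the smallest one, then $k$ is marked. By (\ref{Disc}), $\eta_k$ is then equivalent to the isometry type of $V$, so there are $2\cdot4^{b-1}$ labels. If $\lambda$ has no odd part, then $V$ is split, $b=0$, and there is one label.

We compare this with Lusztig's classification \cite[Chapters 4 and 13]{Lu}. For $\Sp(V)$ and $\SO(V)$, the families of unipotent characters correspond to the Frobenius-stable special classes. A family has $|\bar A|^2$ members, where $\bar A$ is the canonical quotient of the class. The order of $\bar A$ is $2^b$ for $\Sp(V)$, and $2^{b-1}$ for $\SO(V)$ if $b\geq1$ (see \cite{So}). In the latter case each member is stable under $\OO(V)$, and so has two extensions. If $V$ is orthogonal and $b=0$, there are two families of one member each. They are exchanged by $\OO(V)$, and give one character of $\OO(V)$. The two counts agree for every $\lambda$.
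\end{proof}

\begin{lemma}\label{Distinct}
Let $t$ and $t'$ be distinct plain towers, or let $\ell\neq2$ and let them be distinct labelled towers. Then $D^t\not\cong D^{t'}$.
\end{lemma}

\begin{proof}
Let $x$ and $y$ be the nilpotent elements of $t$ and $t'$, and suppose that $D^t\cong D^{t'}$. Then $e_yM^t\neq0$ and $e_xM^{t'}\neq0$. By Proposition \ref{Dominance}, the shapes agree, and $V/\ker x^k\cong V/\ker y^k$ whenever $Y_k=0$. For plain towers this says that $x$ and $y$ are conjugate, so $t=t'$. For labelled towers it says that $\eta=\eta'$, so $t$ and $t'$ differ only in their characters at marked indices. This contradicts Proposition \ref{Signs}.
\end{proof}

\subsection{The classification}

\begin{theorem}\label{CharZero}
If $\ell=0$, then the modules $S^t$, for $t$ a labelled tower, form a complete set of pairwise nonisomorphic irreducible unipotent modules.
\end{theorem}

\begin{proof}
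All the modules are defined over the fraction field of $R$ and are absolutely simple, so we may take $K=\CC$. We follow (\ref{Recursion}) from $k=d$ down to $k=0$. The classes of characters in Theorem \ref{Series} are closed under duality and, for orthogonal groups, under twisting by $\det$.

If $V$ is not orthogonal of odd dimension, then neither is any $V_k$. By Theorem \ref{Series} (a), all constituents of every $M_k$ are unipotent. If $V$ is orthogonal of odd dimension, then so is every orthogonal $V_k$. By Theorem \ref{Series} (b), the constituents of $M_k$ are unipotent for even $k$, and have label $\mathrm{diag}(1,-1,\ldots,-1)$ for odd $k$.

In both cases $S^t\subseteq M_0$ is unipotent. Now apply Corollary \ref{Submodule} and Lemmas \ref{NumberOfLabels} and \ref{Distinct}.
\end{proof}

\begin{theorem}\label{CharEll}
Let $\ell>0$. Let $t$ run over the labelled towers if $\ell$ is odd, and over the plain towers if $\ell=2$. Then the $D^t$ form a complete set of pairwise nonisomorphic simple modules for the unipotent blocks.
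\end{theorem}

\begin{proof}
The $D^t$ are absolutely simple, and they are pairwise nonisomorphic by Lemma \ref{Distinct}.

Suppose first that $\ell$ is odd or that $V$ is unitary. By (\ref{Reduction}) and Theorem \ref{CharZero}, each $D^t$ lies in a unipotent block. By Lemma \ref{NumberOfLabels}, it suffices to know that these blocks have as many simple modules as there are unipotent characters. For unitary and symplectic groups this is Theorem \ref{Count} (a). For $\SO(V)$, the same theorem shows that the unipotent characters and the irreducible Brauer characters of the unipotent blocks afford the same permutation character of $\OO(V)/\SO(V)$. Since $\ell$ is odd, Clifford theory gives the required equality for $\OO(V)$.

Now suppose that $\ell=2$ and $E=\FF_q$. By Theorem \ref{Series} (c) and (\ref{Recursion}), the label of $S^t_\CC$ has square $1$. So $D^t$ lies in a unipotent block, by (\ref{Reduction}). The Cayley transform matches unipotent classes with nilpotent orbits, and Theorem \ref{Count} (b) completes the proof for $\Sp(V)$.

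Finally let $V$ be orthogonal. As $\ell=2$, the simple modules of $\OO(V)$ correspond bijectively to the $\OO(V)$-orbits of simple modules of $\SO(V)$. A nilpotent $\OO(V)$-orbit is a single $\SO(V)$-orbit, unless its shape has no odd part, in which case it splits in two. By Theorem \ref{Count} (b), it is therefore enough to show the following: if the shape of $t$ has no odd part, then $D^t$ has two nonisomorphic constituents on $\SO(V)$.

Such a shape is special and has only one label, and we may take the plain tower $t$ as its labelled tower. The unipotent module $S^t_\CC\otimes\det$ is killed by the same idempotents $e_y$ as $S^t_\CC$. By Theorem \ref{CharZero} and Proposition \ref{Dominance}, it is isomorphic to $S^t_\CC$. Hence $S^t_\CC$ restricts to $\SO(V)$ as $\rho^+\oplus\rho^-$, and any $r\in\OO(V)\setminus\SO(V)$ exchanges the two summands.

The idempotent $f_x$ has rank one on $S^t_\CC$. Say it has rank one on $\rho^+$ and kills $\rho^-$. Then $rf_xr^{-1}$ has rank one on $\rho^-$ and kills $\rho^+$. These ranks are unchanged by reduction modulo $2$, so no composition factor of the reduction on $\SO(V)$ survives both idempotents. Neither idempotent kills $D^t$, so by (\ref{Reduction}) its restriction has two nonisomorphic constituents.
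\end{proof}

This completes the proof of Theorem \ref{Main}.

\begin{remark}
Let $t$ and $t'$ be towers from the list in Theorem \ref{CharEll}. By Proposition \ref{Dominance} and Theorem \ref{MultiplicityOne}, if $D^{t'}$ occurs in a reduction of $S^t_\CC$, then either the shape of $t'$ is strictly dominated by that of $t$, or $t'=t$ and the multiplicity is one. This recovers the known unitriangularity of the decomposition matrices of these blocks \cite{BDT,Ch,Ge1}.
\end{remark}

\subsection{Column removal}

Theorem \ref{Descent} also compares decomposition numbers of different groups. For unitary groups, write $S^\lambda$ and $D^\lambda$ for the modules of the plain tower of shape $\lambda$. Let $d_{\lambda\mu}$ be the multiplicity of $D^\mu$ in a reduction of $S^\lambda_\CC$. The following is an analogue of James's removal rule for $\GL_n(\FF_q)$, in the stable range. In characteristic zero, the map $\eta$ in its proof is the eta correspondence of \cite{GH}.

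\begin{corollary}
Let $V$ and $V'$ have opposite signs, and suppose that $V$ contains a totally isotropic subspace of dimension $m=\dim V'$. Then for every prime $\ell\neq p$ the decomposition matrix of $G(V')$ is a submatrix of the decomposition matrix of $G(V)$. For unitary groups,
$$d_{\lambda+(1^r),\,\mu+(1^r)}=d_{\lambda\mu}\qquad\text{for all }\lambda,\mu\vdash m\text{ and all }r\geq m.$$
\end{corollary}

\begin{proof}
Take $K$ algebraically closed. By hypothesis there is a graded nilpotent $x\in\fg(V)$ with $x^2=0$ and $V^\flat=V'$. Here $x'=0$ and $J'=1$, and Theorem \ref{Descent} gives
\begin{equation}\label{Stable}
e_x\Theta(N)\cong\Omega\otimes N,
\end{equation}
naturally in $N$ and over any $R$-algebra. By Lemma \ref{Action} (a) and (c), $\Omega$ is a simple $U(1)$-module. The group $C$ of graded isometries of $V$ that commute with $x$ maps onto $G'$, and it acts on (\ref{Stable}) diagonally.

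Hence, if $N$ is simple, (\ref{Stable}) is a simple module for $C\ltimes U(1)$, and it determines $N$. So $\Theta(N)$ has exactly one composition factor $\eta(N)$ that is not killed by $e_x$, and $\eta$ is injective. The same holds in characteristic zero. By (\ref{Stable}), the left exact functor $\Theta$ is exact, and commutes with reduction modulo $\ell$, up to modules killed by $e_x$. Therefore the multiplicity of $\eta(N)$ in a reduction of $\eta(\rho')$ equals the multiplicity of $N$ in a reduction of $\rho'$. This is the first statement.

Now let $V$ be unitary of dimension $m+r$, so that $\sh(x)=(2^m,1^{r-m})$. By Theorem \ref{Series} (a), $\eta(S^\mu_\CC)$ is unipotent. So $\eta(D^\mu)$ lies in a unipotent block, and equals $D^\nu$ for some $\nu$. Since $e_xD^\nu\neq0$, Proposition \ref{Dominance} gives $r_1(\nu)\geq m$. Since $D^\nu$ is a subquotient of $\Theta(D^\mu)$, Corollary \ref{Transfer} and Proposition \ref{Dominance} show that $r_1(\nu)\leq m$, and then that $\nu=\bar\nu+(1^r)$ with $\bar\nu\preceq\mu$. The map $\mu\mapsto\bar\nu$ is an injection of a finite poset into itself that never raises an element, so it is the identity. The same argument over $\CC$ gives $\eta(S^\lambda_\CC)=S_\CC^{\lambda+(1^r)}$.
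\end{proof}

\end{document}
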